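\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{propo}{Proposition}[section]
\newtheorem{corol}[propo]{Corollary}
\newtheorem{theor}[propo]{Theorem}
\newtheorem{lemma}[propo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[propo]{Definition}
\theoremstyle{remark}
\newtheorem{remar}[propo]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ns}[1]{{}^*#1}
\newcommand{\df}[1]{\textbf{#1}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\vol}{vol}

\title{Large simplicial arrangements are locally affine}
\author{Claude}
\date{Autonomous unpublished manuscript}

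\begin{document}

\begin{abstract}
A simplicial line arrangement cuts the real projective plane into triangles. Gr\"unbaum conjectured that all but finitely many of them belong to three known families. We determine the local structure of large simplicial arrangements without any additional hypothesis: every local limit is almost surely a triangulation of the affine plane by finitely many classes of parallel lines with algebraic coordinates. We deduce that for each $M$, only finitely many simplicial line arrangements have no point of multiplicity greater than $M$.
\end{abstract}

\maketitle

\section{Introduction}

A finite set of lines in the real projective plane is called simplicial if all its chambers are triangles. Such arrangements go back to Melchior \cite{Me41} and are the rank three case of Deligne's theory \cite{De72}. Three infinite families are known: the near pencils, which are the reducible ones, and two families built from regular polygons. All other simplicial arrangements are called sporadic. About a hundred of them have been found \cite{Gr09,Cu12}, most recently one with $51$ lines \cite{Si26}. Gr\"unbaum conjectured that their number is finite. This has been confirmed in some classes with extra structure.

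\begin{theor}[\cite{CH15,Cu19}, \cite{Ge18}, \cite{PT24}]\label{known}
Each of the following classes of simplicial line arrangements is finite up to combinatorial isomorphism:
\begin{enumerate}
\item the irreducible crystallographic arrangements;
\item the free arrangements whose points have multiplicity at most five;
\item for fixed $K$, the sporadic arrangements $\Ac$ with at most $K|\Ac|$ double points.
\end{enumerate}
\end{theor}

Cuntz's computer-free proof of (1) in \cite{Cu19} takes place in the lattice spanned by the roots. The proof of (3) by Panov and Tahar rests on the structure theorem of Green and Tao \cite{GT13}, which applies when nearly all vertices are triple points. An arbitrary simplicial arrangement comes with no lattice, and Euler's formula only says that its vertices have multiplicity about three on average. In this article we describe the neighbourhood of a typical vertex in that generality.

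An \df{affine simplicial arrangement} is a locally finite set of lines in $\RR^2$ whose chambers are triangles, cf.\ \cite{CMW17,Cu26}. The mirrors of the affine Weyl groups $\tilde A_2,\tilde B_2,\tilde G_2$ are examples. Following Benjamini and Schramm \cite{BS01}, a random rooted graph is the \df{local limit} of a sequence of finite graphs if, for every $r$, the ball of radius $r$ around a uniformly chosen vertex converges in distribution to the ball of radius $r$ around the root.

\begin{theor}[see Theorem \ref{precise}]\label{main}
Let $\Ac_1,\Ac_2,\ldots$ be irreducible simplicial line arrangements with $|\Ac_i|\to\infty$. Then a subsequence of their graphs has a local limit. Every such limit is almost surely the graph of an affine simplicial arrangement which consists of finitely many parallel classes and is defined over the algebraic numbers.
\end{theor}

The conclusion is also geometric. Unless the limit is of type $\tilde A_2$, the lines of $\Ac_i$ near the root are projectively equivalent to the corresponding lines of the affine arrangement. Near almost every double point, for instance, the arrangement thus consists of at least four large pencils with collinear centres. This leads to a finiteness theorem.

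\begin{theor}[Theorem \ref{bounded}]\label{mainbound}
For every $M$ there are, up to combinatorial isomorphism, only finitely many simplicial line arrangements whose points have multiplicity at most $M$.
\end{theor}

This removes both the freeness and the number five from Theorem \ref{known} (2). In \cite{Cu19}, the multiplicities of an irreducible crystallographic arrangement are first bounded by $128$, and a bound for the number of lines is then derived in the lattice. Theorem \ref{mainbound} shows that the second step needs no integrality. We do not prove Gr\"unbaum's conjecture itself, see Remark \ref{missing}, and our bounds are not effective.

The idea is to produce the missing lattice. Section \ref{sec:stars} collects elementary facts. In Section \ref{sec:windows} we attach to a typical region a measure $\nu$ describing the directions of its lines. Section \ref{sec:rigid} shows that regions not of type $\tilde A_2$ are rigid, hence algebraic. If $\nu$ is not purely atomic, then most lines of the region fill a positive part of a box in a lattice over a number field (Section \ref{sec:lattices}). In Section \ref{sec:bounds} we show that such a lattice has no room for the convex polygons surrounding the points of large multiplicity. This last conflict is the one which Cuntz exploits in \cite[Thm.\ 5.4]{Cu19}.

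\section{Stars and pencils}\label{sec:stars}

The \df{multiplicity} of a vertex is the number of lines through it, and its \df{star} is the union of the closed triangles containing it. A \df{pencil} is a set of lines with a common point in the projective plane.

\begin{lemma}[cf.\ {\cite[Section 2]{PT24}}]\label{star}
In an irreducible simplicial arrangement $\Ac$, no two double points are adjacent. The star of a vertex of multiplicity $m$ is a convex polygon with at least $m$ sides. In particular, $m\le|\Ac|/2$.
\end{lemma}

We use the following theorems, see \cite{Be83}, \cite{Sz97} and \cite{TV06}.
\begin{itemize}
\item (Szemer\'edi--Trotter) Any $k$ lines have $O(k^2/m^3+k/m)$ vertices of multiplicity at least $m$.
\item (Beck) Any $k$ lines of which at most $k/2$ are concurrent have at least $ck^2$ vertices, for an absolute $c>0$.
\item (Crossing lemma) If a multigraph with $v$ vertices, $e$ edges and edge multiplicities at most four is drawn with $\chi$ crossings, then $e=O(v+v^{2/3}\chi^{1/3})$.
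\item (Balog--Szemer\'edi and Freiman) Let $A_1,A_2,A_3$ be sets of at most $N$ elements in a torsion-free abelian group, with $\delta N^2$ solutions of $a_1+a_2=a_3$. Then $N/C$ elements of $A_1$ lie in a generalized arithmetic progression of rank at most $C$ and volume at most $CN$, where $C$ depends only on $\delta$.
\end{itemize}

\begin{lemma}\label{formal}
Consider a set of triangles in $\RR^2$ which is connected through common edges. Let vectors $U_z$ be given at the vertices such that $U_z-U_{z'}$ is parallel to $z-z'$ for every edge $zz'$. Then $U_z=U+\delta z$ for some $U\in\RR^2$, $\delta\in\RR$.
\end{lemma}
\begin{proof}
This is clear for one triangle, and $(U,\delta)$ is determined by two vertices.
\end{proof}

For a direction $\theta$ let $n_\theta$ be a unit normal. The \df{offset} of the line $\{n_\theta\cdot x=s\}$ is $s$. When three directions are fixed, we rescale the normals so that their sum is zero. We need two classical facts on functional equations which hold almost everywhere, cf.\ \cite{Ja05}. If $f_1,f_2,f_3$ are measurable maps from $\RR$ to a local field with $\sum f_i(s_i)=0$ for $\sum s_i=0$, then they differ by constants from one continuous homomorphism (Pexider). A measurable real function on $\RR$ whose differences of some fixed order vanish is a polynomial (Fr\'echet).

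A vector field on $\RR^2$ is \df{projective} if it has the form $b+Ax+\ell(x)x$ with $A$ and $\ell$ linear.

\begin{lemma}\label{field}
Let $U:\RR^2\to\RR^2$ be measurable. Assume that for four directions $\theta$, the function $n_\theta\cdot U$ is affine on almost every line of direction $\theta$. Then $U$ is projective almost everywhere.
\end{lemma}
\begin{proof}
Let $f_1,\ldots,f_4$ be these functions. In suitable coordinates $f_1=\alpha(s)+t\beta(s)$. As a linear combination of $f_2$ and $f_3$, it is annihilated by the product of second differences in the second and third directions. Fr\'echet's theorem shows first that $\beta$, and then that $\alpha$ is a polynomial. So $U$ is a polynomial.

The hypothesis passes to homogeneous components and to derivatives. If $U$ is homogeneous of degree two, the cubic form $\det(x,U(x))$ vanishes in four directions, whence $U=\ell(x)x$. If $U$ is homogeneous of degree three, then $\partial_iU=\ell_i(x)x$. With $k=\partial_2\ell_1-\partial_1\ell_2$, the equation $\partial_1\partial_2U=\partial_2\partial_1U$ gives $\ell_1=-kx_2$ and $\ell_2=kx_1$. Thus $k=-2k$ and $U=0$. Higher degrees are excluded by differentiation.
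\end{proof}

\section{Windows}\label{sec:windows}

We work in a countably saturated nonstandard extension and use Loeb measures, see \cite{LW15}. A number is finite if it is bounded by a standard one, and $\st$ is the standard part. We write $a=O(b)$ if $a/b$ is finite, $a\ll b$ if it is infinitesimal, and $a\asymp b$ if $a=O(b)$ and $b=O(a)$. From now on, $\Ac$ is an internal irreducible simplicial arrangement with an infinite number $n$ of lines, seen in a generic affine chart. By Lemma \ref{star} and Beck's theorem it has $\asymp n^2$ vertices.

The \df{component} of a vertex consists of the vertices at finite distance from it in the graph of $\Ac$. The lines through these vertices are the lines of the component. By Szemer\'edi--Trotter, the vertices of multiplicity at least $m$ lie on $O(n^2/m^2+n\log n)$ edges. Hence the neighbours of a null set of vertices form a null set. So almost every component has finite multiplicities and has no edge meeting the line at infinity. We only consider such components.

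A component is \df{hexagonal} if all its vertices are triple points. It is then covered by the graph of $\tilde A_2$. The covering is injective along each line. Two lines of $\tilde A_2$ either meet or cross a third line in different points, so their images are different. The covering is therefore an isomorphism.

\subsection{Positions}

Split the lines, in the cyclic order of their directions, into two halves $I$ and $J$. For each standard $\eps>0$, finitely many such splittings separate all but $\eps n^2$ pairs of lines. It is thus enough to fix $I,J$ and to study vertices lying on a line from each. We may assume that the slopes in $I$ have absolute value less than $1$, and those in $J$ greater than $1$.

Translate the lines so that all intersections become double points, by amounts so small that all strict order relations between vertices and lines survive. A \df{crossing} is an ordered pair $c=(L,L')$ of distinct lines. It lies over the vertex $z(c)=L\cap L'$ of $\Ac$, and it marks a point of the perturbed arrangement. For a point of the plane, let $X$ count the perturbed lines of $J$ to its left and $Y$ those of $I$ below it. In these counts, replace the step function of the distance to each line by a very steep, continuous, strictly increasing function. On every segment, $X$ or $Y$ is then strictly monotone. Hence $\pi=(X,Y)$ is a topological embedding of the plane.

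We call $\pi(c)$ the \df{position} of $c$. Positions of consecutive crossings on a line differ by at most $2$ in the maximum norm. Let $\Box(c,r)$ be the set of crossings whose position is within $r$ of $\pi(c)$, and $\Ac(c,r)$ the set of their lines.

A level of $I$ is the polygonal curve of points on lines of $I$ having a given number of lines of $I$ below them, and similarly for $J$. Each level of $I$ meets each level of $J$ exactly once. So the positions of the crossings in $I\times J$ form, up to infinitesimals, a rectangle in a translate of $\ZZ^2$. We call these crossings \df{grid points}. The group $\ZZ^2$ acts on almost all of them and preserves the Loeb measure.

There are at most $n^2$ crossings, so for almost every grid point $T$ the boxes $\Box(T,r)$ with finite $r$ are finite. If $T$ lies over one of our components, then the union of these boxes is the set of crossings over that component: one inclusion follows by walking along levels, the other by walking along edges. Let $\Omega$ be the union of all these sets, which we also call components.

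By the ergodic theorem for $\ZZ^2$, a bounded measurable function $f$ on $\Omega$ has almost everywhere a \df{local mean}
\[ \lim_{r\to\infty}\ (2r)^{-2}\sum_{c\in\Box(T,r)}f(c). \]
It is constant on components, and its integral over the grid points of a measurable union of components is the integral of $f$ over that union. We often use the following consequence: almost every component which meets a given measurable set meets it with positive local mean.

Moving to the next crossing on $L$ also preserves the measure. So if $c_k$ is the $k$-th crossing after $c$ on its first line $L$, then almost everywhere
\[ \pi(c_k)=\pi(c)+kd+o(k)\qquad(k\to\pm\infty) \]
for some $d\in\RR^2$. A line of $\Ac(c,r)$ has at least $r/2$ crossings in $\Box(c,2r)$, hence
\begin{equation}\label{fewlines}
|\Ac(c,r)|\le 2|\Box(c,2r)|/r=O(r).
\end{equation}
Since $c_1,\ldots,c_k$ involve $k$ different lines, it follows that $d\ne0$.

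\subsection{Passing to a smaller scale}

For a grid point $T$ and an infinite $R\ll n$, let $W(T,R)$ be the set of crossings $c$ for which
\[ x(c)=\st\big((\pi(c)-\pi(T))/R\big)\in\RR^2 \]
exists. We give it the Loeb measure in which each crossing has weight $R^{-2}$. A line $L$ is \df{straight} if $x(c_k)=x(c)+\st(k/R)d$ for some crossing $c\in W(T,R)$ on $L$ and all $k=O(R)$. The resulting line in $\RR^2$ is the \df{shadow} of $L$, and $\theta(L)$ denotes its direction. A function is \df{steady} if its local mean is almost everywhere constant.

\begin{defin}
The set $W(T,R)$ is a \df{window} of radius $R$ if almost all its crossings belong to $\Omega$ and have straight lines, and if the functions $1$ and $|d|\varphi(\theta)$ are steady for all continuous $\varphi$. We write the local mean of the latter as $\int\varphi\,d\nu$. Throughout, $Q=[-1,1]^2$.
\end{defin}

\begin{lemma}\label{shrink}
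Let countably many bounded measurable functions on $\Omega$, or on a window, be given. There is an infinite $R_0$ such that for almost every grid point $T$ and every infinite $R'\le R_0$, the set $W(T,R')$ is a window on which these functions are measurable and steady, with the local means they have at $T$.
\end{lemma}
\begin{proof}
Add to the list the indicator functions of the sets where a local mean lies in a rational interval. Each function is the standard part of an internal one outside a null set, and a null set lies in internal sets of arbitrarily small measure. Add these sets as well. Add also the number of crossings per grid point, together with its truncations; this ensures that no mass is lost outside $\Omega$.

The averages of all these internal functions over dilates of rational rectangles converge almost everywhere. By Egorov's theorem they converge uniformly outside sets of arbitrarily small measure. By overspill, each of the resulting estimates persists up to some infinite scale. The same holds for the limit defining $d$, and we include the internal sets on which its estimates hold. By saturation there is an infinite $R_0$ which is infinitely smaller than all these scales.
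\end{proof}

We call $W(T,R')$ a \df{subwindow}, and passing to it \df{shrinking}. Null sets stay null and steady functions keep their local means. In particular, $\nu$ is unchanged. By shrinking we can make countably many further functions steady, and we can make a given union of components of positive measure conull.

\subsection{Crossings}

Fix a window, and let $\lambda$ be the Loeb measure on its straight lines in which each line has weight $1/R$. By \eqref{fewlines}, two crossings of the window are separated by $O(R)$ lines, so a straight line does not return to the window. Since $\pi$ is an embedding, two straight lines with different directions cross where their shadows meet. Hence the measure on crossings is the restriction of $\lambda\times\lambda$. It is also the product of $\lambda$ with $|d|^{-1}$ times length along the shadows.

A measurable map $\psi$ from the lines to a compact metric space is called steady if all $|d|\varphi(\theta,\psi)$ with continuous $\varphi$ are. Their local means define a measure $\kappa$, the \df{law} of $(\theta,\psi)$. The image of $\lambda$ under $(\theta,\psi,\text{offset of the shadow})$ is then the product of $\kappa$ with Lebesgue measure. In the same way, a steady set $B$ of lines has a law of directions $\nu_B\le\nu$. Pairs of lines with equal shadows are null, so the two lines of almost every crossing have different directions. Conversely, two lines of a component with different directions cross in that component.

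Let $f(L,x)$ be a bounded measurable function of a line and a point of its shadow. Its \df{profile} $f_T$ is defined by writing the local mean of $f|d|\varphi(\theta)$ at $T$ as $\int\varphi f_T\,d\nu$. Let $\EE(\,\cdot\mid x)$ be the conditional expectation on grid points given $x(T)$. The next lemma is a version of the product formula for second moments of stationary line processes, which goes back to Davidson, see \cite{Ka77}.

\begin{lemma}\label{cross}
Let $f,g$ be two such functions.
\begin{enumerate}
\item The local mean of $f(L,x)g(L',x)$ at $T$ is $\iint f_T(\theta)g_T(\theta')|\sin(\theta-\theta')|\,d\nu\,d\nu$.
\item For $\nu\times\nu$-almost every pair $\theta\ne\theta'$,
\[ \EE(f_T(\theta)g_T(\theta')\mid x)=\EE(f_T(\theta)\mid x)\,\EE(g_T(\theta')\mid x). \]
\end{enumerate}
\end{lemma}
\begin{proof}
The number $\hat f(\theta,x)=\EE(f_T(\theta)\mid x)$ is the mean of $f(L,x)$ over the lines whose shadow passes through $x$ in direction $\theta$. Crossings are measured by $\lambda\times\lambda$, so the integral of $fg$ over the crossings above a rectangle $Q'$ is
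\[ \int_{Q'}\iint\hat f(\theta,x)\hat g(\theta',x)|\sin(\theta-\theta')|\,d\nu\,d\nu\,dx. \]
In subwindows where $f$ and $g$ are steady, this formula gives (1). Now multiply $f$ and $g$ by arbitrary functions of the direction, integrate (1) over $Q'$, and compare with the formula. This gives (2).
\end{proof}

A \df{$B$-crossing} is one with both lines in $B$. A crossing is \df{mixed} for a set $\Lambda$ of lines if exactly one of its lines is in $\Lambda$.

\begin{lemma}\label{expand}
Let $B$ be a steady set of lines with $\nu_B\ne0$ non-atomic, and let $\Lambda$ be measurable.
\begin{enumerate}
\item If almost no $B$-crossing is mixed, then $\Lambda\cap B$ is null or conull in $B$.
\item There is $\eta>0$, depending only on $\nu_B$, with the following property. If the proportion of mixed ones among the $B$-crossings above $Q$ is less than $\eta$, then the proportion of those with both lines in $\Lambda$ is not in $[1/3,2/3]$.
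\end{enumerate}
\end{lemma}
\begin{proof}
Let $a(\ell)$ be the conditional probability that a line of $B$ with shadow $\ell$ is in $\Lambda$. The two measures in question are the integrals of $2a(\ell)(1-a(\ell'))$ and of $a(\ell)a(\ell')$ over the pairs meeting in $Q$. If the first vanishes, then for almost every $x\in Q$, the function $a$ is almost surely $0$ or almost surely $1$ on the lines through $x$. This value is constant along two different directions, hence constant on $Q$. Using larger squares we obtain (1). Both integrals are weak-$*$ continuous in $a$, so (2) follows by compactness.
\end{proof}

We apply (1) as follows. If an internal positive function on $B$ takes values of the same order on the two lines of almost every $B$-crossing, then it has the same order almost everywhere. Indeed, compare it with its median on an internal subset of $B$ of finite positive measure.

\section{Rigidity}\label{sec:rigid}

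From here up to Proposition \ref{classes}, we consider a window in which almost no component is hexagonal. Every such component contains four lines which meet pairwise: four lines through a vertex, or, by Lemma \ref{star}, the lines through a double point and two consecutive sides of its star. So \emph{the support of $\nu$ has at least four points}.

\subsection{Positions and coordinates}

Positions were defined by counting. We show that they are nearly affine coordinates.

\begin{propo}\label{affine}
After shrinking and applying an internal affine map to $\Ac$, we have $\st z(c)=x(c)$ on the window. The same holds in its subwindows, each time after a homothety.
\end{propo}
\begin{proof}
Choose four disjoint closed arcs of positive $\nu$-measure, and internal sets $C_1,\ldots,C_4$ of straight lines with directions in these arcs. We take these sets of finite measure, and so large that the components having lines in all four have positive measure. Since $\pi$ is an embedding, the actual directions of the lines in the $C_i$ occupy four disjoint arcs in the same cyclic order. So we may assume that the slopes of any $L_i\in C_i$ satisfy $t_1<t_2<0<t_3<t_4$.

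Order $\bigcup C_i$ by the absolute value of the slope, breaking ties arbitrarily. The relative ranks of the two lines of almost every crossing in this set have different standard parts. Hence there is a rational quantile $a$ of the absolute slopes such that a set of components of positive measure has lines $L_i\in C_i$, two with $|t_i|\le a$ and two with $|t_i|\ge a$. Rescale so that $a=1$, and let $\tau(L)\in\RR\cup\{\infty\}$ be the standard part of the slope. No three of the $\tau(L_i)$ are equal, since their common value would have absolute value $1$ and both signs.

Shrink into this set of components and make $\tau$ steady. The support of the law of $(\theta,\tau)$ then contains four points $(\theta_i,\tau_i)$ with distinct $\theta_i$ and no three $\tau_i$ equal. By saturation, for every line $\ell\subseteq\RR^2$ of direction $\theta_i$ there is $L\in\Ac$ with $\tau(L)=\tau_i$ along which $x$ runs monotonically through $\ell$. We say that $L$ has type $i$ and shadow $\ell$.

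Suppose that the $\tau_i$ take only two values. By the cyclic order, we may relabel so that $\tau_1=\tau_2\ne\tau_3=\tau_4$. Use coordinates for the shadows in which $\theta_1$ is horizontal and $\theta_3$ is vertical, so that $\theta_2,\theta_4$ have slopes of opposite signs. Fix a line $L$ of type $1$ whose shadow is the horizontal axis, and for each $p\in\RR$ a line $M_p$ of type $3$ crossing it at $p$. Let $[p,q]$ be the actual length of $L$ between $M_p$ and $M_q$. By the sine rule, in a triangle with sides of types $1,2,3$ the third side is $\ll$ the first. In a triangle with sides of types $1,3,4$, the side of type $1$ is $\ll$ that of type $3$. Placing two such triangles on $L$ on opposite sides of $M_p$, we find a standard $\delta>0$ with
\[ [p,p+\delta]\ll[p-1,p]\quad\text{and}\quad[p-\delta,p]\ll[p,p+1]\qquad\text{for all }p. \]
Finitely many of these relations add up to $[0,1]\ll[-1,1]$ and $[-1,0]\ll[-1,1]$, which is absurd.

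So three types, say $1,2,3$, have distinct $\tau_i$. After a standard linear map, $\tau_i$ is the slope of $\theta_i$. Consider triangles with sides of these types whose shadows are not concurrent. Their three actual side lengths are of the same order. If a side of one triangle lies inside a side of another, then the first has size $O(\sigma)$, where $\sigma$ is the size of the second. We can thus reflect a triangle in its sides repeatedly, shrinking its shadow very slightly each time. Finitely many steps produce a chain of triangles which surrounds any given bounded set of shadows. Therefore all the triangles have sizes of the same order, say of order $1$, and we may assume that they lie at finite distance from the origin.

Choose a line of type $i$ for each offset $s$ of the shadow, and let $f_i(s)$ be the standard part of its actual offset. The $f_i$ are monotone, and up to a global sign, $\sum f_i(s_i)$ has the sign of $\sum s_i$ whenever the latter is not zero. So Pexider's equation holds at points of continuity. After a homothety, $f_i(s)=s$. Every crossing is enclosed in triangles with arbitrarily small shadows, whence $\st z(c)=x(c)$. The three types persist in subwindows, which gives the last assertion.
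\end{proof}

In particular, the actual direction of a straight line is infinitely close to $\theta(L)$, and in almost every component no angle is infinitesimal. Rescale such a component by a homothety so that one of its triangles has diameter $1$ and contains the origin, and take standard parts. We call the result its \df{picture}. Adjacent triangles have sizes of the same order, so none of them degenerates. By Proposition \ref{affine} for subwindows, the crossings of $\Box(T,2r)\setminus\Box(T,r)$ are infinitely far away after this rescaling, for all small infinite $r$. By underspill, the picture is locally finite. It is thus an affine simplicial arrangement with the same graph as the component.

\subsection{Deformations}

A \df{deformation} of a set of lines assigns to each line $L$ a normal vector field $u_L$, affine along $L$, such that at every vertex $z$ the $u_L(z)$ are the normal components of a single vector $U_z$. It is \df{trivial} if it is induced by a projective vector field. These notions do not depend on the chart.

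\begin{propo}\label{rigid}
An internal deformation $u$ of a set containing the lines of the window agrees with a trivial one on almost every line.
\end{propo}
\begin{proof}
Let $\|u_L\|$ be the length of $u_L$ at the point nearest to the origin plus the length of its derivative. A nonzero affine function has at most one zero, so $|u_L(z(c))|\asymp\|u_L\|$ at almost every crossing $c$ on $L$ with $u_L\ne0$.

Fix a small standard $\eps>0$ and an internal set $\Lc$ consisting of all but a proportion $\eps$ of the straight lines whose shadows meet $Q$. Let $M$ be minimal such that $\|u_L\|\le M$ for all but $\eps|\Lc|$ lines of $\Lc$. Subtract from $u$ a trivial deformation which minimizes $M$. It exists by transfer, being given by the least of hyperfinitely many distances to a linear subspace. Let $\Lambda$ be the set of lines with $\|u_L\|\le CM$ for some standard $C$.

We first show that $\Lambda$ is conull. Suppose that a typical component has a line outside $\Lambda$. On any large finite part of it, divide $u$ by the largest norm and take standard parts. By Lemma \ref{formal} we obtain a nonzero field $U+\delta z$ on that part of the picture, tangent to the lines of $\Lambda$. So the lines of $\Lambda$ form a pencil in the picture. They are parallel, since otherwise the component would have a finite nonzero number of $\Lambda$-crossings. Thus the profile of $\Lambda$ is either identically $1$ or supported on at most one direction.

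Let $w(x)$ be the conditional probability of the first case, and let $a_i(x)$ be the conditional expectation of the profile at $\theta_i$, for three typical distinct directions. Lemma \ref{cross} (2) and the alternative just found give
\[ a_ia_j=w\quad(i\ne j),\qquad\sum_i(a_i-w)\le1-w. \]
If $w>0$, then $a_i=\sqrt w$, and hence $w=1$ or $w\le1/4$. For small $\eps$, more than a quarter of the crossings above $Q$ are $\Lambda$-crossings. So $w=1$ on a set of positive measure. Now $a_i$ depends only on the offset $s_i$ of $x$. Let $E_i\subseteq\RR$ be the set where it equals $1$. For almost all $s_1+s_2+s_3=0$, any two of the conditions $s_i\in E_i$ imply the third. The convolution of two sets of positive measure is positive on an interval, so each $E_i$ contains almost all of an interval. Adding these intervals repeatedly shows that the $E_i$ are conull. Hence $w=1$, and $\Lambda$ is conull. If $M=0$, we are done.

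Otherwise let $M=1$, and let $\bar u_L=\st u_L$. By Lemma \ref{formal}, $\st U_z=U+\delta z$ on each picture. Here $\delta=0$, since otherwise a set $\{|\st U_z|\le C\}$ would meet the component in a finite nonempty set. So $U$ is a function of the component, and $\exp(is\,n_{\theta(L)}\cdot\bar u_L(x))$ has the profile $\exp(is\,n_\theta\cdot U)$. By Lemma \ref{cross} (2), the variables $n_\theta\cdot U$ for typical distinct directions are pairwise independent given $x$.

We argue as in Kac's characterization of the normal law \cite{Kac39}. Three of these variables can be scaled to $V$, $V'$ and $V+V'$. Pairwise independence gives
\[ \chi(s+t)\chi'(t)=\chi(s)\chi(t)\chi'(t) \]
for the characteristic functions of $V$ and $V'$. With $s=-t$ small we get $|\chi(t)|=1$. So $V$ is constant given $x$, and likewise $V'$. Thus $U=U(x)$, and $n_\theta\cdot U$ is affine on almost every shadow. By Lemma \ref{field}, $U$ is projective. Subtracting it makes almost all $\|u_L\|$ infinitesimal, which contradicts the minimality of $M$.
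\end{proof}

\begin{corol}\label{algebraic}
The lines of almost every component are the image, under an internal projective map, of a standard set of lines with real algebraic coordinates. This set is projectively equivalent to the picture.
\end{corol}
\begin{proof}
Let $Z_{r,K}$ be the internal set of grid points $T$ such that some deformation of $\Ac(T,K)$ is not trivial on $\Ac(T,r)$. Fix a standard $r$, and suppose that the intersection of the $Z_{r,K}$ over all standard $K$ has positive measure. By overspill, so has $Z_{r,K}$ for an infinite $K$. Shrink to a window $W(T_0,R)$ with $R\ll K$ in which this is still true. For each of its points $T\in Z_{r,K}$, the deformations of $\Ac(T_0,K/2)$ which are trivial on $\Ac(T,r)$ form a proper subspace. By transfer, one deformation avoids all these subspaces. This contradicts Proposition \ref{rigid}.

Now take a typical component and four of its lines which are in general position in the picture, and move them to the standard frame. If some line of the component had a coordinate transcendental over $\QQ$, there would be a derivation of the field $\ns\RR$ not vanishing on it. Differentiating the coordinates of lines and vertices would deform each of the finite sets $\Ac(T,K)$, fixing the frame and moving that line. We have just excluded this. The projective map from the algebraic set to the rescaled component is determined by the four lines, so it has an invertible standard part.
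\end{proof}

\section{Lattices}\label{sec:lattices}

In this section we assume that $\nu$ is not purely atomic. Let $D$ be an internal set which agrees almost everywhere with the set of lines whose direction is not an atom of $\nu$. In a subwindow, the shadows of a pencil form a pencil by Proposition \ref{affine}, so every pencil is null in $D$. By underspill we obtain, for almost every $T$:
\begin{equation}\label{sparse}
\begin{array}{l}
\text{the proportion of $D$-crossings in $\Box(T,r)$ with a line in a given pencil}\\
\text{tends to $0$ as $r\to\infty$, uniformly in the pencil.}
\end{array}
\end{equation}

\subsection{Integrality}

A \df{pattern} is a standard finite set of lines with real algebraic coordinates which contains the standard frame. There are countably many patterns. By Corollary \ref{algebraic}, almost every $\Ac(T,r)$ with large finite $r$ is projectively equivalent to one of them. After shrinking, all sets defined in terms of $D$ and the patterns of finite boxes are steady. We only use patterns which occur with positive local mean, and hence in almost every component.

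For a number field $F$ and a finite set $S$ of its places containing the archimedean ones, let $\Oc$ be the ring of $S$-integers. We always take $S$ so large that $\Oc$ is a principal ideal domain.

\begin{propo}\label{integral}
Let $\eps>0$ be standard. After shrinking, there are a finite $r_0$, a field $F\subseteq\RR$ generated by the coordinates of finitely many patterns, a set $S$, internal projective coordinates, and a steady internal set $G$ of grid points such that:
\begin{enumerate}
\item for $T\in G$, the set $\Ac(T,r_0)$ is the image of one of these patterns under a matrix $g_T\in\GL_3(\ns\Oc)$;
\item the crossings which lie in no $\Box(T,r_0)$ with $T\in G$ have local mean less than $\eps$.
\end{enumerate}
\end{propo}
\begin{proof}
Take $\eta$ from Lemma \ref{expand} for $D$. Choose a large finite $r_1$ and a finite list of patterns. Let $G_1$ be the set of grid points $U$ for which $\Ac(U,r_1)$ is equivalent to a listed pattern, and for which any two pencils are involved in less than a proportion $\eta/4$ of the $D$-crossings of $\Box(U,r_1)$. By \eqref{sparse}, we can arrange that the boxes with $U\notin G_1$ contribute less than a proportion $\eta/4$ of the $D$-crossings of all boxes.

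Call an internal set $\Lambda$ of lines \emph{closed} if for each $U\in G_1$, either $\Lambda$ or its complement meets $\Ac(U,r_1)$ in a union of two pencils. Averaging over boxes shows that in every subwindow, less than a proportion $\eta$ of the $D$-crossings are mixed for a closed set. So by Lemma \ref{expand}, the following internal statement holds for almost every $T$ and all small infinite $r$:
\begin{quote}
$\Box(T,1.01r)$ has at most $1.1$ times as many $D$-crossings as $\Box(T,r)$, and for every closed $\Lambda$, the proportion $P_\Lambda(T,r)$ of $D$-crossings of $\Box(T,r)$ with both lines in $\Lambda$ is not in $[1/3,2/3]$.
\end{quote}
By underspill and overspill, there are a finite $r_0\ge100$, an infinite $K$ and an internal set $G$ of nearly full measure above $Q$, such that the statement holds for $T\in G$ and $r_0\le r\le K$. We may also require that for $T\in G$ the set $\Ac(T,r_0)$ is the image of a pattern from a second finite list under a projective map $g_T$, and that two pencils are involved in less than a tenth of the $D$-crossings of $\Box(T,r_0)$.

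Shrink to a radius $\ll K$ so that (2) holds, and let $T,T'\in G$ lie in the new window. The number $P_\Lambda$ cannot jump over $[1/3,2/3]$ when $r$ grows by one, nor when we pass from $\Box(T,K/2)$ to the slightly larger $\Box(T',1.005K/2)$. Consequently:
\begin{equation}\label{spread}
\begin{array}{l}
\text{if a closed set contains $\Ac(T,r_0)$ up to two pencils,}\\
\text{then its intersection with $\Ac(T',r_0)$ is not a union of two pencils.}
\end{array}
\end{equation}

Let $F$ be generated by the two lists. Represent the lines of the patterns by vectors, and choose $S$ so that these are integral and their nonzero $3\times3$ minors are units. Use coordinates in which one of the $g_T$ is the identity, and call a line \df{rational} if it is defined over $\ns F$. A set without four lines in general position is a union of two pencils, and four lines in general position determine a projective map. So the rational lines form a closed set, and by \eqref{spread} all $g_T$ are defined over $\ns F$.

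Let $\mathfrak p$ be an internal prime of $\ns\Oc$ and $h$ a nonzero linear form over its residue field. Let $\Lambda$ consist of the rational lines whose reduction is annihilated by $h$. Consider the image of a listed pattern under a map $g$. If $g$ is not defined over $\ns F$, then the image meets $\Lambda$ in a union of two pencils. Otherwise scale $g$ to have a nonzero reduction $\bar g$. By the choice of $S$, the vectors of the pattern which reduce into a proper subspace form a pencil. So $\Lambda$ contains the image up to a pencil if $h\bar g=0$, and meets it in a pencil if $h\bar g\ne0$. Thus $\Lambda$ is closed, and by \eqref{spread} no $T\in G$ has $h\bar g_T=0$. As $\mathfrak p$ and $h$ are arbitrary, a primitive matrix for $g_T$ lies in $\GL_3(\ns\Oc)$.
\end{proof}

By Corollary \ref{algebraic}, all lines in the component of a typical $T\in G$ have the form $g_Ty$ with $y$ standard and algebraic, and $y\in F^3$ for the rational ones. Let $B$ be the set of rational lines in $D$. We may assume that it is steady; then $\nu_B$ is nonzero and non-atomic.

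\subsection{The other places}

Let $v_0\in S$ be the place given by $F\subseteq\RR$. Call a matrix over $\ns F_v$ \df{bounded} if it and its inverse have finite entries.

\begin{propo}\label{places}
After shrinking, there is for each $v\in S\setminus\{v_0\}$ a matrix $h_v\in\GL_3(\ns F_v)$ such that $h_vg_T$ is a multiple of a bounded matrix for almost all $T\in G$.
\end{propo}
\begin{proof}
We treat one place at a time. Let $f,f'$ be nonzero linear forms over $\ns F_v$. Each of $fg_T$, $f'g_T$ is a multiple of a form with nonzero standard part. So $|f'/f|_v$ has constant order on the rational lines of a component outside two pencils. By \eqref{sparse} and Lemma \ref{expand}, it has the order of its median almost everywhere on $B$.

Choose $f_1\ne0$ and an independent form $f_2$. Add a multiple of $f_1$ to $f_2$ so as to minimize the median of $|f_2/f_1|_v$. The minimum is positive because pencils are null in $B$, and we scale it to be of order $1$. Then $\psi=\st(f_2/f_1)\in F_v$ is defined almost everywhere and takes each value on a null set. In particular, it differs on the two lines of almost every $B$-crossing. Shrink so that $\psi$ is steady. The last property persists, so neither $\theta$ nor $\psi$ has an atom under their joint law $\kappa$. In the new window choose $f_3$ in the same way, minimizing modulo $f_1$ and $f_2$, and let $\varphi=\st(f_3/f_1)$. Then
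\begin{equation}\label{notaffine}
\varphi\ne a+b\psi\quad\text{almost everywhere, for any }a,b\in F_v.
\end{equation}

Let $h_v=(f_1,f_2,f_3)$, and let $\gamma_T$ be the standard part of $h_vg_T$ scaled to have norm of order $1$. Its image depends only on the component. It contains $(1,\psi(L),\varphi(L))$ for all lines $L\in B$ of the component outside a pencil, so its rank is at least two. If the rank is three on a set of positive measure, we shrink into this set and are done.

Suppose that the rank is two almost everywhere. Then $\varphi=a+b\psi$ on almost all lines of $B$ in a component, with $a,b\in F_v$ depending on the component. Let $\rho$ be the local mean of $|d|$ times a bounded continuous function of $(\psi,\varphi)$ on $B$. As $\nu_B$ is non-atomic, Lemma \ref{cross} (2) gives $\EE(\rho^2\mid x)=\EE(\rho\mid x)^2$. So the local distribution of $(\psi,\varphi)$, and with it $(a,b)$, is a function of $x$.

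It follows that for $\kappa$-almost every $(\theta,\psi)$, the function $a(x)+b(x)\psi$ is constant in direction $\theta$. Three such functions with distinct $\theta$ and distinct $\psi$ satisfy Pexider's equation after scaling. Hence $(a,b)=Ax+\mathrm{const}$ for a continuous homomorphism $A:\RR^2\to F_v^2$. By \eqref{notaffine}, $A\ne0$. So $v$ is archimedean, $F_v\subseteq\CC$. The complex matrix $A$ is invertible, for otherwise $\psi$ would be almost surely constant. After an affine change of the complex plane, we have $(a,b)=x$. Thus the image of $\gamma_T$ is the pencil through the point $x(T)$.

Extend the embedding given by $v$ to a field embedding $\sigma:\RR\to\CC$, and consider the complex lines $L^\sigma=h_v\,\ns\sigma(L)$ for all $L\in\Ac$. Since $\gamma_T$ has rank two, $\st L^\sigma$ passes through $x(T)$ for all lines of the component but at most one. So for almost every $L$, the line $\st L^\sigma$ is the complexified shadow of $L$, and the slopes of $L$ and $L^\sigma$ are infinitely close. A triangulation is determined up to homothety by the slopes of its edges. Hence a component and its conjugate have the same picture. The algebraic set of Corollary \ref{algebraic} is therefore projectively equivalent, line by line, to its image under $\sigma$. So $\sigma$ fixes all our patterns, and hence $F$. This means that $v=v_0$.
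\end{proof}

\subsection{The size of the triangles}

By Dirichlet's unit theorem, the absolute values of a unit of $\ns\Oc$ at the places of $S\setminus\{v_0\}$ can be prescribed up to bounded factors. So we may assume that the $h_vg_T$ are themselves bounded. Likewise, we represent each rational line $L$ by a primitive vector $p_L\in\ns\Oc^3$ with $|h_vp_L|_v\asymp1$ for $v\ne v_0$, uniformly in $L$. Such a vector is unique up to a standard unit.

We also view a vector $p$ as an affine function on the plane of Proposition \ref{affine}. Its coefficients are $h_{v_0}p$ for a real matrix $h_{v_0}$, and we denote its linear part by $\xi(p)$.

\begin{lemma}\label{equal}
After a homothety of the plane and a scaling of $h_{v_0}$, almost all triangles have diameter $\asymp1$, almost all rational lines have $|\xi(p_L)|\asymp1$, and $\prod_{v\in S}|\det h_v|_v\asymp1$.
\end{lemma}
\begin{proof}
Let $\rho_T$ be the diameter of a triangle at $T\in G$. For a rational line $L$ of this component, $g_T^{-1}p_L$ is standard. By the last assertion of Corollary \ref{algebraic}, the numbers $|\xi(p_L)|$ have a common order $k_T$ on the component, and $|\det(h_{v_0}g_T)|\asymp k_T^3\rho_T$. By Lemma \ref{expand}, the order of $k_T$ does not depend on $T$. By the product formula for the unit $\det g_T$, neither does that of $|\det g_T|_{v_0}$. So we can normalize to $k_T\asymp\rho_T\asymp1$, and the product formula gives the last claim.
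\end{proof}

A null set of very large triangles could still take up most of the area. We exclude this next.

\begin{propo}\label{size}
After shrinking, the normalization of Lemma \ref{equal} can be chosen so that $\st(z(c)/R)=x(c)$.
\end{propo}
\begin{proof}
By Lemma \ref{star}, we may assume that our patterns contain three concurrent lines. Hence there are standard $\alpha_i\in F^\times$ and an internal set of crossings $(L_1,L_2)$ above $Q$, of positive measure, with
\[ \alpha_1p_{L_1}+\alpha_2p_{L_2}=\alpha_3p_{L_3} \]
for a third line $L_3$ through the same vertex. We may assume that the $|\xi(p_{L_i})|$ and the angles at these crossings are uniformly bounded above and below. Only $O(R)$ lines occur, by \eqref{fewlines}. Apply the theorems of Balog--Szemer\'edi and Freiman first to the lines $L_1$ and then to the lines $L_2$, each time after discarding the lines which occur in few of the crossings. We obtain sets $B_1,B_2$ of lines, still having a set $Z$ of these crossings of positive measure, whose vectors lie in progressions of finite rank and volume $O(R)$.

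For $i=1,2$, the differences of the vectors of $B_i$ therefore lie in $\phi(K\cap\ns\ZZ^e)$, where $e$ is finite, $\phi$ is linear, and $K$ is a symmetric convex body with $O(R)$ lattice points. We may assume that $\xi\circ\phi$ is bounded on $K$. For the vertex $z$ of a typical crossing of $Z$, let
\[ K_s=\{k\in K: |\phi(k)(z)|\le s\}. \]
The span $V$ of the lattice points of $K_s$ is the same for all standard $s$ beyond some $s_0$. The component has infinitely many lines of $B_i$, and its picture is locally finite. So the linear form $\phi(k)(z)$ takes arbitrarily large finite values on $K\cap V$. By convexity, and because the central section is the largest,
\[ \vol(K_s\cap V)\ge\frac{s}{2es_0}\vol(K_{s_0}\cap V). \]
The body $K_{s_0}\cap V$ contains a basis of $V$ consisting of lattice points, so its volume is at least a standard multiple of the covolume. Fix a small standard $\delta>0$. By van der Corput's form of Minkowski's theorem, $\delta K_s$ has at least $cs$ lattice points for all large standard $s$, with a standard $c>0$. By overspill this holds, for both values of $i$, for one infinite $s$ and on a subset $Z'\subseteq Z$ of positive measure. We may take $s$ as small as Lemma \ref{shrink} requires.

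For $(L_1,L_2)\in Z'$, add to $p_{L_i}$ the images of these lattice points. As $\delta$ is small, we get at least $c^2s^2$ pairs of affine functions whose zero lines meet within $O(s)$ of $z$. Here we count the functions by their indices in the enlarged progressions, so that altogether there are only $O(R^2)$ pairs. Vertices more than a large multiple of $s$ apart use disjoint sets of pairs. Hence the vertices of $Z'$ are covered by $O(R^2/s^2)$ discs of radius $O(s)$. So on a set of positive measure, at least $c's^2$ crossings have their vertices within $O(s)$ of $z$, with a standard $c'>0$.

Take a subwindow of radius $s$ at such a point. By Proposition \ref{affine}, its vertices are $z+\sigma(x+o(1))$ for some $\sigma$. If $|\sigma|\gg s$, then a set of crossings of positive measure has $x=0$, which is impossible. If $|\sigma|\ll s$, then $\asymp s^2$ triangles of area $\asymp1$ lie in an area $\ll s^2$. So $|\sigma|\asymp s$, and a homothety with ratio $\asymp1$ completes the proof.
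\end{proof}

Only two consequences of the lattice will be needed.

\begin{corol}\label{lattice}
For each small standard $\eps>0$ there is a subwindow, normalized as above, with a steady internal set $E$ of lines and a standard $C$ such that:
\begin{enumerate}
\item the crossings with a line outside $E$ have local mean less than $\eps$, and $\nu_E$ is not purely atomic;
\item if two lines of $E$ meet in $z$ at an angle $\eta$, then every line of $E$ missing $z$ has distance at least $1/(C\eta)$ from $z$;
\item for each standard $\eta>0$, at most $C\eta^3R^2$ vertices above $Q$ lie on two lines of $E$ making an angle at most $\eta$.
\end{enumerate}
\end{corol}
\begin{proof}
Let $E$ consist of the rational lines with $1/C'\le|\xi(p_L)|\le C'$. For large $C'$, (1) follows from Proposition \ref{integral} after shrinking.

For three lines of $E$ which are not concurrent, the determinant of their vectors is a nonzero element of $\ns\Oc$. So the product of its absolute values over $S$ is at least $1$. By Lemma \ref{equal}, the determinant of the three affine functions is bounded below. Up to bounded factors it is the product of the angle and the distance in (2).

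A vertex as in (3) is represented by $w=p_L\wedge p_{L'}\in\ns\Oc^3$. The vectors $(\wedge^2h_v)w$ are uniformly bounded for $v\ne v_0$, and $(\wedge^2h_{v_0})w$ has coordinates $O(\eta)$, $O(\eta R)$, $O(\eta R)$. By Lemma \ref{equal}, these conditions define a box of volume $O(\eta^3R^2)$ in $\prod_{v\in S}\ns F_v^3$. By (1) and Lemma \ref{cross}, such vertices occur all over $Q$, so the box contains three independent lattice vectors. A dilate of it by a factor depending only on $F$ and $S$ then contains a fundamental domain of $\ns\Oc^3$. Hence the number of its lattice points is at most a constant times its volume.
\end{proof}

\section{Bounds}\label{sec:bounds}

We may assume that the number of vertices of each multiplicity is steady. Let $I(m)$ be the local mean of the number of incidences between lines and vertices of multiplicity at least $m$. It does not change under shrinking. Szemer\'edi--Trotter gives $I(m)\le C/m^2$, and the stars give more. In the next two proofs, all counts are divided by $R^2$, and $o(\cdot)$ refers to standard parameters.

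\begin{lemma}\label{fewfans}
If $\nu$ is not purely atomic, then $I(m)=o(m^{-2})$ as $m\to\infty$.
\end{lemma}
\begin{proof}
Apply Corollary \ref{lattice}. Let $Z$ be the set of vertices above $Q$ with multiplicity $m_z\ge m$, and let $P_z$ be the perimeter of the star of $z$. It is enough to count over the internal subsets of $Z$ on which $m_z$ and $P_z$ are bounded. By Szemer\'edi--Trotter and \eqref{fewlines},
\[ |Z|\le C_0m^{-3},\qquad\sum_{z\in Z}m_z^2\le C_0m^{-1}, \]
where $C_0$ denotes constants independent of $\eps$. By Lemma \ref{star}, $I(m)$ is at most the total number of sides of these stars.

Suppose that a star has $k$ sides on lines of $E$, with $k$ large. Among them are three consecutive ones along which the boundary turns by $O(1/k)$ and has length $O(P_z/k)$. The first two lines meet at an angle $O(1/k)$, at a positive distance $O(P_z/k^2)$ from the third. By Corollary \ref{lattice} (2), we get $k\le C(1+P_z^{1/3})$ for every star, with a new $C$. By H\"older's inequality, the number of sides in $E$ is at most
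\[ C|Z|+C|Z|^{2/3}\Big(\sum_{z\in Z}P_z\Big)^{1/3}. \]
By Proposition \ref{size}, the stars are bounded by $O(R)$ lines within a square of side $O(R)$, and each edge lies on two stars. So $\st P_z$ is integrable over all vertices above $Q$, and the last sum tends to $0$ as $m\to\infty$. There are thus $o(m^{-2})$ sides in $E$.

For the other sides we use Sz\'ekely's method \cite{Sz97}. Split $Z$ into five sets of pairwise non-adjacent vertices, and consider one of them. Its stars have disjoint interiors. For each line $L\notin E$, list in order the stars having a side on $L$. Join the centres of consecutive ones by a curve running to the side, along $L$, and on to the next centre. Two stars have at most four common supporting lines, so at most four curves join the same centres. After the curves are pushed off the centres which they pass, they cross at most $C_0(\eps+1/m)$ times. Here the first term accounts for crossings of lines outside $E$, and the second for $O(m_z^2)$ crossings near each centre. The number of curves differs negligibly from the number of sides. By the crossing lemma, it is at most $C_0(m^{-3}+m^{-2}(\eps+1/m)^{1/3})$.

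Hence $\limsup m^2I(m)\le C_0\eps^{1/3}$ for every $\eps>0$.
\end{proof}

\begin{theor}\label{atomic}
The measure $\nu$ is purely atomic.
\end{theor}
\begin{proof}
Suppose not, and fix $E$ as in Corollary \ref{lattice}. For a power $\eta$ of two, let $Z_\eta$ be the set of vertices above $Q$ at which the least angle between lines of $E$ lies in $(\eta/2,\eta]$. Let $J(\eta)$ be the sum of their multiplicities. For each $\delta>0$, Corollary \ref{lattice} (3) gives
\[ J(\eta)\le C\eta^3\cdot\delta/\eta+4I(\delta/\eta). \]
So $J(\eta)=o(\eta^2)$ as $\eta\to0$, by Lemma \ref{fewfans}. At a vertex of $Z_\eta$, each line of $E$ makes an angle at most $t$ with at most $4t/\eta$ others. The $E$-crossings with angle at most $t$ therefore have measure at most
\[ \sum_{\eta\le2t}\frac{4t}{\eta}J(\eta)=o(t^2). \]
By Lemma \ref{cross} (1) and dyadic summation, the pairs of directions with $0<|\theta-\theta'|\le t$ have $\nu_E\times\nu_E$-measure $o(t)$. But divide the circle of directions into arcs of length $t$. By Cauchy--Schwarz, the non-atomic part of $\nu_E$ alone contributes at least a positive constant times $t$.
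\end{proof}

\begin{propo}\label{classes}
The measure $\nu$ has finitely many atoms.
\end{propo}
\begin{proof}
In a typical picture, each atom $\alpha$ gives a doubly infinite sequence of parallel lines, and there are no other lines. For such a line $L$, let $a_k(L)$ be the signed distance to the $k$-th next one. Take a typical line $L'$ from another class. The ratios $a_k(L)/a_1(L')$ lie in a fixed countable set: by Corollary \ref{algebraic} the finite parts of pictures have countably many projective types, and three fixed parallel classes determine them up to homothety. By the ergodic theorem along $L'$, the frequencies of these values add up to one. So, given $r$ and $\delta>0$, the numbers $a_k(L)$ with $|k|\le r$ lie in a finite set $\Sigma_\alpha$, except for a set of lines of density less than $\delta$ in the class.

Comparing with two fixed atoms in Lemma \ref{cross} (1), we find $c>0$ such that for every atom $\theta$, the vertices on lines of direction $\theta$ have local mean at least $c\,\nu(\theta)$. By Lemma \ref{star}, at least half of them are not double points. Choose a finite set $\Theta$ of atoms whose complement has measure less than $c/4$, and let $\theta\notin\Theta$. The vertices on a line of direction $\theta$ and on two lines with directions in $\Theta$ then have local mean at least $c\,\nu(\theta)/4$.

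Hence there are $\alpha\ne\beta$ in $\Theta$ and a line of direction $\theta$ with the following property. Among its vertices on lines of direction $\alpha$ or $\beta$, those on both have density at least $c'$, where $c'>0$ does not depend on $\theta$. Take $r>10/c'$ and $\delta<c'/10$. Two of these vertices are at most $r$ lines apart in both classes, with the first lying on no exceptional line. Their difference has offsets in $\Sigma_\alpha$ and $\Sigma_\beta$. This leaves finitely many possibilities for $\theta$.
\end{proof}

\begin{theor}\label{precise}
Let $\Ac$ be an internal irreducible simplicial arrangement with infinitely many lines. For almost every vertex, either its component is hexagonal, or the lines and the graph of its component are the image, under an internal projective map, of an affine simplicial arrangement with algebraic coordinates and finitely many parallel classes. In the second case, at least four classes are infinite.
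\end{theor}
\begin{proof}
Otherwise the exceptions have positive measure in $\Omega$ for some splitting $I,J$, and by Lemma \ref{shrink} they are conull in some window. This remains so under shrinking. By Theorem \ref{atomic} and Proposition \ref{classes}, almost every picture in a suitable subwindow has finitely many parallel classes, at least four and all infinite. By Corollary \ref{algebraic}, the component is projectively equivalent to its picture and to an algebraic set of lines. In the latter, the line joining the centres of the classes is algebraic, and we may send it to infinity. So these components are not exceptions.
\end{proof}

Theorem \ref{main} follows by taking $\Ac=\Ac_i$ for infinite indices $i$. The distribution of the component of a random vertex is the local limit of a subsequence, and every local limit of a subsequence arises in this way.

For the last theorem we need two results on cubics. By Chasles' theorem, the points dual to any finite set of lines of a hexagonal component lie on a cubic curve \cite[Section 4]{GT13}. If $k$ of the $n$ points dual to a simplicial arrangement lie on an irreducible cubic, then $n\ge\frac87k-3$ \cite[Prop.\ 1.7]{PT24}.

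\begin{theor}\label{bounded}
For every $M$, the simplicial line arrangements whose points have multiplicity at most $M$ have a bounded number of lines.
\end{theor}
\begin{proof}
Otherwise there is such an $\Ac$ with infinite $n$, and it is irreducible. It has no infinite pencil, so almost every component is hexagonal by Theorem \ref{precise}. We identify lines with their dual points.

On a reducible cubic, every collinear triple meets a linear component, and these components carry at most $3M$ of our points. So for a large standard $r$, the lines passing within graph distance $r$ of a typical vertex lie on an irreducible cubic. Two irreducible cubics share at most nine points. Hence this cubic is unique, and it is constant on the component. We use it as an internal label for the grid points.

Divide the grid into dyadic squares. Call a grid point \emph{$k$-rich} if its label occurs at least $k^{1.9}$ times in its square of side $k$. By overspill, almost all grid points are $k$-rich for all small infinite powers $k$ of two. Let $k<K\le k^{1.2}$ with $K\le2n$. As in \eqref{fewlines}, the grid points of a $K$-square involve $O(K)$ lines on average. So we lose a proportion $O(K^{-0.01})$ of the grid points by discarding the squares with more than $N=K^{1.01}$ lines.

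In a remaining square, a label with $j$ lines occurs at most $j^2$ times. So the label of a $k$-rich point has $j\ge k^{0.95}\gg\sqrt N$ lines in the square. These sets of lines meet pairwise in at most nine elements. By inclusion and exclusion, there are at most $2N/k^{0.95}$ of them, and their sizes add up to at most $(1+o(1))N$. The number of points in the square which are $k$-rich but not $K$-rich is thus at most
\[ \sum\min(j^2,K^{1.9})\le K^{0.95}\sum j\le2K^{1.96}. \]

Now pass from a small infinite $k$ to a single square of side between $n$ and $2n$, in steps with $k^{1.05}\le K\le k^{1.2}$. The losses $O(K^{-0.01})$ have an infinitesimal sum. So almost every pair in $I\times J$ lies on a cubic containing at least $n^{0.95}$ points of $\Ac$. By the same count, these cubics are disjoint up to $o(n)$ points altogether. Therefore one of them contains almost all of $I$ and almost all of $J$. This contradicts the inequality $n\ge\frac87k-3$.
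\end{proof}

\begin{remar}\label{missing}
Theorem \ref{precise} describes neighbourhoods of arbitrarily large fixed radius. It does not show that the pencils and cubics found there contain a positive proportion of all lines. We obtained this only for irreducible cubics in the last proof, where two of them share few points. Distinct regions of parallel lines can share a whole pencil, and so our argument does not join them. For this reason it stops short of Gr\"unbaum's conjecture, which predicts that $\tilde A_2$ is the only limit that occurs.
\end{remar}

\begin{thebibliography}{CMW17}

\bibitem[Be83]{Be83} J.~Beck, \emph{On the lattice property of the plane and some problems of Dirac, Motzkin and Erd\H{o}s in combinatorial geometry}, Combinatorica \textbf{3} (1983), 281--297.

\bibitem[BS01]{BS01} I.~Benjamini and O.~Schramm, \emph{Recurrence of distributional limits of finite planar graphs}, Electron. J. Probab. \textbf{6} (2001), no.~23.

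\bibitem[Cu12]{Cu12} M.~Cuntz, \emph{Simplicial arrangements with up to 27 lines}, Discrete Comput. Geom. \textbf{48} (2012), 682--701.

\bibitem[Cu19]{Cu19} M.~Cuntz, \emph{A bound for crystallographic arrangements}, arXiv:1903.00300.

\bibitem[Cu26]{Cu26} M.~Cuntz, \emph{Simplicial arrangements with special vertex}, arXiv:2607.17785.

\bibitem[CH15]{CH15} M.~Cuntz and I.~Heckenberger, \emph{Finite Weyl groupoids}, J. Reine Angew. Math. \textbf{702} (2015), 77--108.

\bibitem[CMW17]{CMW17} M.~Cuntz, B.~M\"uhlherr, and Ch.~J. Weigel, \emph{Simplicial arrangements on convex cones}, Rend. Semin. Mat. Univ. Padova \textbf{138} (2017), 147--191.

\bibitem[De72]{De72} P.~Deligne, \emph{Les immeubles des groupes de tresses g\'en\'eralis\'es}, Invent. Math. \textbf{17} (1972), 273--302.

\bibitem[Ge18]{Ge18} D.~Geis, \emph{Combinatorics of free and simplicial line arrangements}, arXiv:1809.09362.

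\bibitem[GT13]{GT13} B.~Green and T.~Tao, \emph{On sets defining few ordinary lines}, Discrete Comput. Geom. \textbf{50} (2013), 409--468.

\bibitem[Gr09]{Gr09} B.~Gr\"unbaum, \emph{A catalogue of simplicial arrangements in the real projective plane}, Ars Math. Contemp. \textbf{2} (2009), 1--25.

\bibitem[Ja05]{Ja05} A.~J\'arai, \emph{Regularity properties of functional equations in several variables}, Springer, 2005.

\bibitem[Kac39]{Kac39} M.~Kac, \emph{On a characterization of the normal distribution}, Amer. J. Math. \textbf{61} (1939), 726--728.

\bibitem[Ka77]{Ka77} O.~Kallenberg, \emph{A counterexample to R.~Davidson's conjecture on line processes}, Math. Proc. Cambridge Philos. Soc. \textbf{82} (1977), 301--307.

\bibitem[LW15]{LW15} P.~A. Loeb and M.~P.~H. Wolff (eds.), \emph{Nonstandard analysis for the working mathematician}, 2nd ed., Springer, 2015.

\bibitem[Me41]{Me41} E.~Melchior, \emph{\"Uber Vielseite der projektiven Ebene}, Deutsche Math. \textbf{5} (1941), 461--475.

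\bibitem[PT24]{PT24} D.~Panov and G.~Tahar, \emph{Simplicial arrangements with few double points}, arXiv:2409.01892.

\bibitem[Si26]{Si26} T.~S.~R. Silva, \emph{A sporadic simplicial arrangement of $51$ lines}, arXiv:2610.28874.

\bibitem[Sz97]{Sz97} L.~A. Sz\'ekely, \emph{Crossing numbers and hard Erd\H{o}s problems in discrete geometry}, Combin. Probab. Comput. \textbf{6} (1997), 353--358.

\bibitem[TV06]{TV06} T.~Tao and V.~Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
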